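# Construction of non-compact Ricci-pinched manifolds with pointwise almost non-negative curvature operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge 4$ and $\eta>0$ we construct a complete, non-compact $n$-manifold whose Ricci curvature is positive and uniformly pinched, and whose curvature operator is at least $-\eta$ times the scalar curvature at every point. In particular $\operatorname{Ric}\ge\epsilon|\mathrm{Rm}|\,g>0$. Hence Hamilton's pinching conjecture fails above dimension three even when the smallest Ricci eigenvalue controls the whole curvature tensor. The four-dimensional example is glued along a binary tree from collapsing pieces, each bounded by three lens spaces.

## 1 Introduction

A Riemannian manifold is *Ricci-pinched* if $\operatorname{Ric}\ge\epsilon\operatorname{Scal}g\ge0$ for some constant $\epsilon>0$. Hamilton conjectured that a complete Ricci-pinched 3-manifold is compact or flat (Chow et al. 2006, Conjecture 3.39). Chen and Zhu (2000) confirmed this for bounded, non-negative sectional curvature. The general case follows from the work of Lott (2024), Deruelle et al. (2022) and Lee and Topping (2022), and Huisken and Körber (2024) gave a second proof.

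In dimension three the Ricci tensor determines the curvature, so the conjecture has more than one extension to higher dimensions. One can pinch the whole curvature operator. After results of Ni and Wu (2007), Brendle and Schoen (2009) and others, Deruelle et al. (2026) proved that a complete manifold is compact or flat if $\mathrm{Rm}-\epsilon\operatorname{Scal}\operatorname{Id}$ lies in the PIC1 cone. One can also keep only the Ricci pinching and ask whether the manifold is compact or Ricci-flat. This was recently shown to be false for all $n\ge4$ (*Ricci pinching on Riemannian manifolds*, 2026).

Ricci pinching alone says nothing about the Weyl tensor, and this leaves a natural condition between these two. In dimension three, Ricci pinching is equivalent to
$$\operatorname{Ric}\ge\epsilon\,|\mathrm{Rm}|\,g. \tag{1.1}$$
Deruelle et al. (2024) raise Hamilton's question for other pinching conditions and prove a dynamical version for this one. Namely, a complete immortal Ricci flow that satisfies (1.1) uniformly, has $|\mathrm{Rm}|\le C/t$ and has Euclidean volume growth is flat. To our knowledge, it was not known whether (1.1) by itself forces a complete manifold to be compact or flat. In this paper we show that it does not in any dimension $n\ge4$, even if the negative part of the curvature operator is an arbitrarily small fraction of the scalar curvature.

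Our construction belongs to the family of Ricci-positive gluings of Sha and Yang (1989), Perelman (1997) and Menguy (2000). We use variants of Perelman's core and of the slowly varying cones of Colding and Naber (2013). The closest earlier construction is that of Zhou (2024), who fills cones over three-dimensional spherical space forms with $\operatorname{Ric}\ge0$, with a slope that depends on the group. We have to fill infinitely many lens spaces with one slope and one pinching constant. We achieve this by keeping the local geometry in a compact family and varying the lattice of a torus action, as one does in Dehn filling (Anderson 2006).

### 1.1 Results

We view $\mathrm{Rm}$ as an operator on $\Lambda^2$, equal to the identity on the unit sphere. Our main theorem is the following.

**Theorem 1.1.** *Let $n\ge4$ and $\eta>0$. There exist $\epsilon>0$ and a complete, non-compact, simply connected Riemannian $n$-manifold $(M,g)$ with base point $o$, such that at every point:*

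1. $\epsilon\operatorname{Scal}g\le\operatorname{Ric}\le(\tfrac12-\epsilon)\operatorname{Scal}g$,
2. $\mathrm{Rm}\ge-\eta\operatorname{Scal}\operatorname{Id}$,
3. $\operatorname{Scal}\ge\epsilon\,(1+d(o,\cdot))^{-2}$.

Property 2 bounds $|\mathrm{Rm}|$ by a multiple of $\operatorname{Scal}$, so $M$ satisfies (1.1). The upper bound in property 1 says that the Einstein tensor is pinched as well. In dimension three this would mean pinched positive sectional curvature. Our $\epsilon$ depends on $\eta$, and we make no claim for $\eta=0$.

The proof has two parts. In Section 2 we construct four-dimensional pieces with two incoming boundary components and one outgoing component, each modelled on a round cone. The essential point is Proposition 2.8, which allows the outgoing slope to be larger than both incoming slopes.

In Section 3 we find an infinite class of lens spaces that can be decomposed using only a compact family of these pieces. This proves the theorem for $n=4$, and a warped product gives the other dimensions.

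In Section 4 we look at the global properties of the construction and show

**Proposition 1.2.** *For $n=4$, the manifold $M$ has an effective isometric $T^2$-action, infinite second Betti number and zero asymptotic volume ratio.*

**Proposition 1.3.** *For every $\eta>0$ there is an $\epsilon>0$ such that properties 1 and 2 of Theorem 1.1 hold, with $\operatorname{Scal}>0$, on closed simply connected 4-manifolds of arbitrarily large Euler characteristic.*

## 2 The building blocks

Fix $\eta>0$. Let $\mathcal C$ be the set of four-dimensional algebraic curvature operators $R$ with
$$R+\eta\operatorname{Scal}(R)\operatorname{Id}>0,\qquad 0<\operatorname{Ric}(R)<\tfrac12\operatorname{Scal}(R).$$
This is an open, convex, $O(4)$-invariant cone. If $K_{ij}$ are the sectional curvatures in an orthonormal basis, then
$$\operatorname{Ric}_{ii}=\sum_{j\ne i}K_{ij},\qquad \tfrac12\operatorname{Scal}-\operatorname{Ric}_{ii}=\sum_{j<l,\ j,l\ne i}K_{jl}. \tag{2.1}$$
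Hence $\mathcal C$ contains all positive operators. Properties 1 and 2 of Theorem 1.1 hold whenever the curvature operators of a metric are positive multiples of elements of one compact subset of $\mathcal C$.

The torus $T^2=\mathbb R^2/\mathbb Z^2$ acts on $S^3\subset\mathbb C^2$ in the standard way. In this section all metrics are invariant and all identifications are equivariant.

### 2.1 Collars and necks

**Definition 2.1.** A *collar* is a metric $dt^2+F(t)^2h$ near a boundary component $S^3$, where
$$F>0,\qquad F'>0,\qquad F''<0,\qquad \sec(h)>F'^2.$$
It is *outgoing* if $\partial_t$ points out of the manifold, and *incoming* otherwise. Its *link* is the metric $F'^2h$, evaluated at the boundary. If the link is $\delta^2g_{S^3}$, the collar is *round of slope $\delta$*.

The link does not change when the metric is rescaled. The curvature operator of $dt^2+F^2h$ has eigenvalues
$$-F''/F\quad\text{and}\quad(\kappa-F'^2)/F^2, \tag{2.2}$$
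where $\kappa$ runs over the eigenvalues of $\mathrm{Rm}(h)$. So it is positive on a collar.

We round corners with the *regularised minimum* $\frac12(F_-+F_+-|F_--F_+|_\varsigma)$. Here $|\cdot|_\varsigma$ is smooth, even and convex, and equals $|\cdot|$ outside $(-\varsigma,\varsigma)$. The first derivative of the regularised minimum is a convex combination of $F_\pm'$. Its second derivative is at most the same convex combination of $F_\pm''$.

**Lemma 2.2.** *Suppose two manifolds have curvature in $\mathcal C$, the first has an outgoing collar with link $H$, and the second has an incoming collar with link $c^2H$, where $0<c<1$. After rescaling, they can be glued to a manifold with curvature in $\mathcal C$. Only the warping function near the junction is changed.*

*Proof.* Rescale so that the boundaries are isometric. The collars are then $dt^2+F_\pm^2H$ for $\pm t\ge0$, with $F_-(0)=F_+(0)$ and $F_-'(0)=1>c=F_+'(0)$. Extend both functions slightly past $0$ and take their regularised minimum with $\varsigma$ small. By (2.2), the curvature operator stays positive. $\square$

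The next lemma changes the shape of a link at almost no cost in volume. It is a version of the construction of Colding and Naber (2013) for the cone $\mathcal C$.

**Lemma 2.3.** *Let $H_s$, $s\in[0,1]$, be a smooth path of metrics on $S^3$ with $\sec>1$ and constant volume, and let $0<c<1$. There is a metric on $I\times S^3$ with curvature in $\mathcal C$, incoming link $c_0^2H_0$ and outgoing link $c_1^2H_1$, where $c<c_1<c_0<1$.*

*Proof.* By Moser's argument, applied with invariant vector fields, we may assume that the volume form of $H_s$ does not depend on $s$. We may also assume that the path is constant near its endpoints. For large $L$ put $\nu=L^{-3/2}$, $F=r^{1-\nu}$ and
$$g=dr^2+F^2H_{(\log r)/L},\qquad r\in[1,e^L].$$
Both $F/r$ and $F'$ converge uniformly to $1$ as $L\to\infty$. The shape operator of a slice is $(F'/F)\operatorname{Id}+S$, where $S$ is trace-free and $r|S|+r^2|\nabla S|=O(L^{-1})$.

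By the Gauss, Codazzi and Riccati equations, $r^2\mathrm{Rm}$ differs by $o(1)$ from the operator that equals $\mathrm{Rm}(H_s)-\operatorname{Id}>0$ on $\Lambda^2TS^3$ and vanishes on $\partial_r\wedge TS^3$. This operator satisfies all the strict inequalities defining $\mathcal C$, except that its Ricci tensor has kernel $\mathbb R\partial_r$. For a unit vector $X$ tangent to $S^3$ and large $L$,
$$\operatorname{Ric}(\partial_r,\partial_r)=-3\frac{F''}{F}-|S|^2\ge\frac{2L^{-3/2}}{r^2},\qquad \operatorname{Ric}(\partial_r,X)=(\operatorname{div}S)(X)=\frac{O(L^{-1})}{r^2}.$$
Since $L^{-2}\ll L^{-3/2}$, the Ricci tensor is positive definite. The two ends are collars, with $c_0=1-\nu$ and $c_1=(1-\nu)e^{-\nu L}$. $\square$

We call this metric a *neck*. On necks and on collars, the slices have positive mean curvature $3F'/F$.

### 2.2 The core

Consider the blow-up of a ball in $\mathbb C^2$ at the origin, and let $e_1,e_2$ be the standard basis of $\mathbb Z^2$. The circles generated by $e_1$, $e_2$ and $e_3:=e_1+e_2$ fix two discs and the exceptional sphere respectively. Elsewhere the action is free.

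Remove small invariant balls around the two fixed points of $T^2$ and call the result $W$. In $W$ the three fixed surfaces are disjoint cylinders, which we call the *axes*. The orbit space is a hexagon whose sides alternate between axes and boundary components.

**Proposition 2.4.** *There is a metric on $W$ with curvature in $\mathcal C$ such that the outer boundary has a round outgoing collar of some slope $\delta_{\rm out}<1$, and the two inner boundaries have round incoming collars of some slope $\delta_{\rm in}<1$.*

*Proof.* Write $g_{S^3}=\sigma_1^2+\sigma_2^2+\sigma_3^2$, with $\sigma_3$ dual to the Hopf field, and consider
$$dt^2+a^2\sigma_3^2+b^2(\sigma_1^2+\sigma_2^2).$$
In the obvious orthonormal frame, with index $0$ for $\partial_t$, the diagonal entries of $\mathrm{Rm}$ are
$$K_{03}=-\frac{a''}{a},\qquad K_{01}=K_{02}=-\frac{b''}{b},$$
$$K_{13}=K_{23}=\frac{a^2}{b^4}-\frac{a'b'}{ab},\qquad K_{12}=\frac{4-b'^2}{b^2}-\frac{3a^2}{b^4}.$$
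The other non-zero entries pair complementary planes and have absolute value at most $2|a'b-ab'|/b^3$. In particular, $\operatorname{Ric}$ is diagonal.

For small $\tau$, take $a_-=\tau\sin(t/\tau)$ and $b_-=\cosh(t/4)$ on $[0,t_0]$, where $t_0=\pi\tau/4$. This metric closes up smoothly along the exceptional sphere at $t=0$. It has $K_{03}=\tau^{-2}$, $K_{12}\ge3$ and $K_{01},K_{13}\ge-\frac1{16}$.

Beyond $t_0$ put $a_+=a_-(t_0)F$ and $b_+=b_-(t_0)F$, where $F(t_0)=1$ and $F''(t_0)=-\tau^{-2}$. The Berger metric on the slice $t=t_0$ has positive curvature. So we can choose $F'(t_0)>0$ small enough that the continuation is a collar and that $a_+'<a_-'$ and $b_+'<b_-'$ at $t_0$.

Join $a_\pm$ and $b_\pm$ by regularised minima. In the rounding region, $a'$ and $b'$ are positive, and $a',b',a'',b''$ exceed their left-hand values at $t_0$ by at most $o(1)$ as $\varsigma\to0$. Therefore, up to the start of the collar,
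$$K_{03}\ge\tfrac12\tau^{-2},\qquad K_{12}\ge2,\qquad K_{01},K_{13}\ge-\tfrac18,$$
and the off-diagonal entries have absolute value at most $3$. Each sum in (2.1) has three terms, exactly one of which is $K_{03}$ or $K_{12}$, so each is positive. Also $\mathrm{Rm}\ge-4$ and $\operatorname{Scal}\ge\tau^{-2}$. For small $\tau$ the curvature lies in $\mathcal C$.

Berger metrics give a positively curved path from the link to a round metric. Normalise this path to constant volume and shrink it until Lemmas 2.3 and 2.2 apply. Attaching the neck gives a round outgoing collar.

It remains to treat the fixed points, where we use a logarithmic cut-off as in Gao and Yau (1986). In normal coordinates $x$ at a fixed point, let $g_1$ be the metric of constant curvature $1$. It has the same 1-jet at $0$ as our metric $g$. Let $\chi=\chi_0(\nu\log|x|)$, where $0\le\chi_0\le1$ equals $1$ on $(-\infty,-2]$ and $0$ on $[-1,\infty)$. Then $|x||\partial\chi|+|x|^2|\partial^2\chi|=O(\nu)$.

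On the support of $\chi$, the curvature of $(1-\chi)g+\chi g_1$ is therefore
$$(1-\chi)\mathrm{Rm}_g(0)+\chi\operatorname{Id}+o(1)\qquad\text{as }\nu\to0.$$
By convexity it lies in $\mathcal C$ for small $\nu$. Removing geodesic balls of a small radius $\rho$ leaves round incoming collars of slope $\cos\rho$. $\square$

From now on, the metric on $W$ is fixed.

### 2.3 Changing the cone angles

We want to use the local geometry of $W$ with other lattices, so we separate the two.

**Definition 2.5.** A *block* consists of:

- a compact polygon $Q$, with some pairwise disjoint sides called *axes*;
- a *label* $v\in\mathbb R^2\setminus\{0\}$ for each axis, defined up to sign;
- an $\mathbb R^2$-invariant metric on $(Q\setminus\text{axes})\times\mathbb R^2$.

Near an axis with label $v$, the metric must extend smoothly after we divide by $\mathbb Zv$ and collapse the circles $\mathbb Rv/\mathbb Zv$ over that axis. A family of blocks is *uniform* if it is a finite union of families that depend smoothly on a parameter in a compact set.

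If all labels are primitive vectors of $\mathbb Z^2$, then dividing by $\mathbb Z^2$ turns a block into a smooth compact Riemannian manifold with boundary. Its curvature is that of the block. The manifold $W$ comes from a block with labels $e_1,e_2,e_3$. Collars and necks come from blocks with labels $e_1,e_2$, and a linear change of $\mathbb R^2$ replaces these by any other basis.

Replacing a label $e_i$ by $e_i/k$, for a real number $k\ge1$, creates a cone angle $2\pi/k$. We smooth it with the following profile, which is constructed in Appendix A.

**Lemma 2.6.** *For $\Lambda\ge1$ and $\zeta>0$ there is a smooth even function $\varphi\colon\mathbb R\to[0,1]$, supported in $[-\zeta,\zeta]$ and with $\varphi(0)=1$, such that for all $k\in[1,\Lambda]$ and $y>0$ the function $Y(y)=y\,k^{\varphi(y)}$ satisfies*
$$|y\varphi'\log k|\le\zeta,\qquad -\frac{Y''}{Y}\ge\frac{\varphi\log k}{\zeta}-\zeta.$$

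Write the collars of $W$ as $dt^2+F^2g_{S^3}$, and fix a positive invariant function $B$ on $W$ that equals $F$ near the boundary. Near an axis, let $V$ be the $2\pi$-periodic Killing field that vanishes on it. Put $f=|V|$ and $y=f/B$. Then
$$g=\bar g+f^2\omega^2,$$
where $\bar g$ is the metric on the quotient by the flow of $V$, and $\omega(V)=1$. For $k\in[1,\Lambda]$ we replace $f$ near the axis by
$$\tilde f=f\,k^{\varphi(y)}=B\,Y(f/B).$$
Doing this at the three axes with parameters $k_1,k_2,k_3$ gives a metric $\tilde g$.

On the collars $y$ equals $\sin\vartheta$ or $\cos\vartheta$, where $\vartheta\in[0,\frac\pi2]$ is the usual coordinate on $S^3/T^2$. So there $\tilde g=dt^2+F^2h_{k_i,k_j}$, with
$$h_{k,l}=d\vartheta^2+k^{2\varphi(\sin\vartheta)-2}\sin^2\!\vartheta\,d\xi_1^2+l^{2\varphi(\cos\vartheta)-2}\cos^2\!\vartheta\,d\xi_2^2. \tag{2.3}$$
Here $\xi_1,\xi_2$ are the $2\pi$-periodic angles belonging to the new labels.

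**Proposition 2.7.** *Fix $\Lambda$. If $\zeta$ is sufficiently small, then for all $k_1,k_2,k_3\in[1,\Lambda]$ the metric $\tilde g$ defines a block with labels $e_i/k_i$ and curvature in $\mathcal C$. Moreover, for $k,l\in[1,\Lambda]$,*
$$\sec(h_{k,l})>\max(\delta_{\rm in}^2,\delta_{\rm out}^2),\qquad \frac{2\pi^2}{kl}\le\operatorname{Vol}(h_{k,l})\le\frac{4\pi^2}{kl}.$$

*Proof.* In polar Fermi coordinates $(x,\rho,\phi)$ around an axis, rotation invariance gives
$$\bar g=d\rho^2+\bar g_{ij}\,dx^idx^j,\qquad f=\rho(1+\rho^2q),\qquad \omega=d\phi+A_i\,dx^i,$$
where $\bar g_{ij}$, $q$ and $A_i$ are smooth functions of $(x,\rho^2)$. The function $\varphi(y)$ is also smooth in $(x,\rho^2)$. Hence $\tilde g$ has the same form with respect to the angle $k\phi$, and it closes up smoothly for the label $e_i/k$.

These expressions also show that $\Omega=d\omega$, $\bar\nabla\Omega$, $f^{-1}\bar\nabla^2f$ and $\bar\nabla^2B$ are bounded near the axis, and that $|dy|$ is bounded above and away from zero there. In what follows we work on $\{y\le\zeta\}$, and the constants $c,C>0$ depend only on $W$, $B$ and $\Lambda$.

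Let $E_0$ be the unit vertical vector and $E_a$ a horizontal orthonormal frame. O'Neill's formulas (Besse 1987, Chapter 9) for $\bar g+f^2\omega^2$ have the form
$$R_{abcd}=\bar R_{abcd}+f^2\,\Omega*\Omega,\qquad R_{abc0}=f*\bar\nabla\Omega+df*\Omega,$$
$$\langle R(E_a\wedge E_0),E_b\wedge E_0\rangle=-f^{-1}\bar\nabla^2_{ab}f+f^2\,\Omega*\Omega,$$
where $*$ denotes universal bilinear expressions. The same formulas hold for $\tilde g$ with $\tilde f$ in place of $f$. Both $f$ and $\tilde f$ are $O(\zeta)$. By Lemma 2.6, $d\tilde f=k^\varphi df+O(\zeta)$. Differentiating $\tilde f=BY(f/B)$ twice gives
$$\frac{\bar\nabla^2\tilde f}{\tilde f}=\frac{\bar\nabla^2f}{f}+\frac{Y''}{Y}\,dy^2+y\varphi'\log k\left(\frac{\bar\nabla^2f}{f}-\frac{\bar\nabla^2B}{B}\right),$$
and the last term is $O(\zeta)$. In these frames we obtain
$$\tilde R=R+\kappa\,\Pi+(k^\varphi-1)R^{\rm mix}+O(\zeta). \tag{2.4}$$
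Here $\Pi$ is the orthogonal projection onto the line spanned by $\nabla y\wedge E_0$, the tensor $R^{\rm mix}$ consists of the components $R_{abc0}$ of $R$, and
$$\kappa=-|dy|^2\,\frac{Y''}{Y}\ge\frac{c\,\varphi\log k}{\zeta}-C\zeta.$$

The operator $R$ lies in a compact subset of $\mathcal C$. We first check the two conditions on the Ricci tensor. The Ricci contraction of $R^{\rm mix}$ consists of the components $\operatorname{Ric}_g(E_0,E_a)$. These are $O(\zeta)$, because on the axis every normal vector is an eigenvector of $\operatorname{Ric}_g$ by rotation invariance. The operator $\Pi$ is the curvature operator of $S^2\times\mathbb R^2$, so it satisfies $0\le\operatorname{Ric}\le\frac12\operatorname{Scal}$. Since $\kappa\ge-C\zeta$, both conditions persist for small $\zeta$.

For the remaining condition, use $k^\varphi-1\le C\varphi\log k$ to get
$$\tilde R+\eta\operatorname{Scal}(\tilde R)\ \ge\ R+\eta\operatorname{Scal}(R)+\Big(\frac{2\eta c}{\zeta}-C\Big)\varphi\log k-C(1+\eta)\zeta.$$
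The right-hand side is positive for small $\zeta$.

The same calculation applies on the unit sphere $S^3$, where $B=1$ and $\Omega=0$. It gives $\sec(h_{k,l})\ge1-C\zeta$. The volume bounds follow from (2.3), since $0\le\varphi\le1$ and the support of $\varphi$ shrinks with $\zeta$. $\square$

### 2.4 Increasing the slope

Put $\gamma=\delta_{\rm out}^3/64$.

**Proposition 2.8.** *Let $\mathcal A\subset(\mathbb R\setminus\{0\})^2$ be compact, and let $m$ be an upper bound for $|\alpha|$ and $|\beta|$ on $\mathcal A$. For every sufficiently small $\delta>0$ there is a uniform family of blocks $P_{\alpha,\beta}$, $(\alpha,\beta)\in\mathcal A$, with curvature in $\mathcal C$ and the following properties:*

1. *The labels are $v$, $w$ and $u=\alpha v+\beta w$, for a basis $v,w$ of $\mathbb R^2$.*
2. *The boundary between $v$ and $w$ has a round outgoing collar of slope greater than $2\delta$.*
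3. *The boundaries between $v$ and $u$, and between $u$ and $w$, have round incoming collars of slope less than $(m/\gamma)^{1/3}\delta$.*

*Proof.* Define $k>0$ by
$$\frac{\delta_{\rm out}^3}{k^2|\alpha\beta|}=(3\delta)^3,$$
and put $(k_1,k_2,k_3)=(k|\alpha|,k|\beta|,k)$. For small $\delta$ these numbers are at least $1$ on all of $\mathcal A$. Choose a common upper bound $\Lambda$ and apply Proposition 2.7. Up to sign, the labels are
$$v=\frac{e_1}{k\alpha},\qquad w=\frac{e_2}{k\beta},\qquad u=\frac{e_3}{k}=\alpha v+\beta w.$$
The outgoing link $\delta_{\rm out}^2h_{k_1,k_2}$ has volume at least $2\pi^2(3\delta)^3$. The incoming link $\delta_{\rm in}^2h_{k_1,k_3}$ has volume at most
$$\frac{4\pi^2}{k^2|\alpha|}=2\pi^2\cdot\frac{54\,|\beta|\,\delta^3}{\delta_{\rm out}^3}<2\pi^2\cdot\frac m\gamma\,\delta^3.$$
The same bound holds for the other incoming link.

Each of the three links has the form $\delta_*^2h_{p,q}$, with $\delta_*\in\{\delta_{\rm in},\delta_{\rm out}\}$. The path
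$$H_s=\delta_*^2\left(\frac{\operatorname{Vol}(h_{p,q})}{\operatorname{Vol}(h_{p^s,q^s})}\right)^{2/3}h_{p^s,q^s},\qquad s\in[0,1],$$
joins the round metric of the same volume to this link. Since $\varphi\le1$, the volume of $h_{p^s,q^s}$ is non-increasing in $s$. So the factor in brackets is at most $1$, and $\sec(H_s)>1$ by Proposition 2.7.

Take $c$ close to $1$. At the outgoing boundary, attach the neck that Lemma 2.3 gives for the reversed path. At each incoming boundary, attach the neck for the path $c^{-2}H_s$. Lemma 2.2 applies at all three junctions, and the volume bounds give properties 2 and 3.

The profile $\varphi$ is the same for all $(\alpha,\beta)\in\mathcal A$. The other choices are $c$, $L$ and the rounding parameters, and they are subject to open conditions. The choices made for one $(\alpha,\beta)$ therefore work on a compact neighbourhood of it in $\mathcal A$, where the result depends smoothly on the parameter. Finitely many such neighbourhoods cover $\mathcal A$. $\square$

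**Remark 2.9.** If $m\le\gamma$, the slope more than doubles. This is consistent with Bishop–Gromov comparison. After dividing by a lattice, the fundamental group of the outgoing boundary is larger than those of the incoming boundaries by the factors $|\beta|^{-1}$ and $|\alpha|^{-1}$.

## 3 The gluing problem

Write $[v,w]$ for the determinant of two vectors in $\mathbb Z^2$. By a *pair* we mean two linearly independent primitive vectors $(v,w)$, considered up to the action of $GL_2(\mathbb Z)$. Its *index* is $N=|[v,w]|$, and there are finitely many pairs of each index.

A pair determines the lens space $S^3/(\mathbb Z^2/\langle v,w\rangle)$. A *filling* of the pair is a compact $T^2$-manifold bounded by this lens space, with curvature in $\mathcal C$ and a round outgoing collar.

### 3.1 Splitting lens spaces

We first fill every pair without any uniformity. For $\operatorname{Ric}\ge0$, compare Zhou (2024).

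**Lemma 3.1.** *Every pair has a filling.*

*Proof.* We use induction on $N$. If $N=1$, take a geodesic ball of radius less than $\pi/2$ in $S^4$.

If $N>1$, the half-open parallelogram spanned by $v$ and $w$ contains a non-zero lattice vector, and hence a primitive one $u=\alpha v+\beta w$. Since $v$ and $w$ are primitive, $0<\alpha,\beta<1$. The pairs $(v,u)$ and $(u,w)$ have indices $\beta N$ and $\alpha N$, so they have fillings. Apply Proposition 2.8 to $\mathcal A=\{(\alpha,\beta)\}$, with $\delta$ so small that the incoming slopes are below the slopes of these fillings. Then glue using Lemma 2.2. $\square$

To obtain uniform constants, we need splittings for which $|\alpha|$ and $|\beta|$ are at most $\gamma$ and bounded away from zero. The next class of pairs is closed under such splittings.

**Definition 3.2.** A *chain* is a sequence $z_0,\dots,z_m$ in $\mathbb Z^2$, with $m\ge1$, such that
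$$|[z_{i-1},z_i]|=1\quad(0<i\le m),\qquad |[z_{i-1},z_{i+1}]|\in\{3,6\}\quad(0<i<m).$$
A pair is *admissible* if it consists of the two ends of a chain.

**Lemma 3.3.** *For a chain, put $x_i=|[z_0,z_i]|$ and $y_i=|[z_i,z_m]|$. Then for $0<i<m$,*
$$2x_i\le x_{i+1}\le7x_i,\qquad 2y_i\le y_{i-1}\le7y_i,\qquad 2x_iy_i\le|[z_0,z_m]|\le7x_iy_i.$$

*Proof.* We have $z_{i+1}=\pm z_{i-1}+b_iz_i$ with $|b_i|\in\{3,6\}$. So $x_{i+1}$ differs from $|b_i|x_i$ by at most $x_{i-1}$. Since $x_0=0$, the first estimate follows by induction. The second is symmetric to it.

For the third, write
$$z_0=\pm x_iz_{i-1}\pm x_{i-1}z_i,\qquad z_m=\pm y_iz_{i+1}\pm y_{i+1}z_i.$$
Then $[z_0,z_m]=\pm b_ix_iy_i\pm x_iy_{i+1}\pm x_{i-1}y_i$. Each of the last two terms has absolute value at most $\frac12x_iy_i$. $\square$

Put $N_0=784/\gamma^2$.

**Lemma 3.4.** *Let $(v,w)$ be admissible of index $N\ge N_0$. There is a primitive vector $u=\alpha v+\beta w$ such that $(v,u)$ and $(u,w)$ are admissible and*
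$$\frac{\gamma}{294}\le|\alpha|,|\beta|\le\gamma. \tag{3.1}$$

*Proof.* We let a new chain branch off near the middle of a chain from $v$ to $w$. As $i$ runs from $1$ to $m-1$, the ratio $x_i/y_i$ goes from at most $1$ to at least $1$. It grows by a factor of at most $49$ in each step. So we can fix $i$ with $\frac17\le x_i/y_i\le7$. Put $\mu=\min(x_i,y_i)$. Lemma 3.3 gives $N\le49\mu^2$, and hence $\mu\ge4/\gamma$.

After changing the sign of $z_{i+1}$ if necessary, $z_{i+1}=z_{i-1}+bz_i$. Put $c=-b$ if $|b|=3$, and $c=b/2$ if $|b|=6$. Define
$$u_0=z_i,\qquad u_1=z_{i-1}+cz_i,\qquad u_{j+1}=3u_j-u_{j-1}.$$
Both $|c|$ and $|c-b|$ lie in $\{3,6\}$. Therefore
$$z_0,\dots,z_i,u_1,\dots,u_r\qquad\text{and}\qquad z_m,\dots,z_i,u_1,\dots,u_r$$
are chains for every $r\ge1$.

The numbers $s_r=|[z_i,u_r]|$ start at $s_1=1$, tend to infinity and satisfy $s_{r+1}\le3s_r$. Choose $r$ with $\gamma\mu/12<s_r\le\gamma\mu/4$, and put $u=u_r$. Applying Lemma 3.3 to the old and the new chain gives
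$$|\beta|=\frac{|[v,u]|}{|[v,w]|}\in\Big[\frac{2s_r}{7y_i},\frac{7s_r}{2y_i}\Big].$$
Since $\mu\le y_i\le7\mu$, this implies (3.1) for $\beta$. The argument for $\alpha$ is the same, with $x_i$ in place of $y_i$. $\square$

Fix one such $u$ for each admissible pair of index at least $N_0$. We call $(v,u)$ and $(u,w)$ the *children* of $(v,w)$.

**Lemma 3.5.** *There is an infinite sequence of admissible pairs $p_0,p_1,\dots$ in which each $p_j$ is a child of $p_{j+1}$. Their indices tend to infinity.*

*Proof.* By Lemma 3.3 there are admissible pairs of arbitrarily large index. By (3.1), passing repeatedly to a child gives arbitrarily long sequences that end in the finite set of pairs of index less than $N_0$. Also by (3.1), each pair is a child of only finitely many pairs. König's lemma gives the infinite sequence. Along it, the index grows by a factor of at least $1/\gamma$ in each step. $\square$

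### 3.2 The complete manifold

Choose a filling for each of the finitely many admissible pairs of index less than $N_0$, and call these fillings *leaves*. Let $\mathcal A$ be the compact set defined by (3.1). Fix $\delta>0$ so small that Proposition 2.8 applies with $m=\gamma$, and that every leaf has slope greater than $2\delta$.

Call a boundary component *standard of slope $\sigma$* if, up to scaling, the metric near it is $dt^2+\sin^2\!t\,g_{S^3}$, with the boundary at $\cos t=\sigma$. Using Lemma 2.2, attach thin bands of the round $S^4$ to the leaves and to the blocks $P_{\alpha,\beta}$. In this way we make all outgoing boundaries standard of slope $2\delta$ and all incoming boundaries standard of slope $\delta$. The family of blocks remains uniform. We refer to the resulting leaves and blocks as *pieces*.

A *spacer* is a metric $dt^2+F^2g_{S^3}$ with $F''<0$, a standard incoming boundary of slope $2\delta$, and a standard outgoing boundary of slope $\delta$. The ratio $D$ of its outgoing radius to its incoming radius can be any sufficiently large number. We use one spacer throughout. Standard boundaries of the same slope fit together smoothly after rescaling, so no further rounding is needed.

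We now define a filling $X(p)$ of each admissible pair $p=(v,w)$ by induction on the index.

- If the index is less than $N_0$, then $X(p)$ is the leaf.
- Otherwise, take $P_{\alpha,\beta}$ with the labels $v,u,w$ of Lemma 3.4 and divide it by $\mathbb Z^2$. This is a smooth manifold, since the labels are primitive. To each incoming boundary attach the corresponding quotient of a rescaled spacer, and then a rescaled copy of the filling of the child.

Define the *scale* $\lambda$ of a piece to be the radius of its outgoing boundary. A spacer has the scale of the piece just inside it. We take $D$ so large that the scale of a child is at most half the scale of its parent. By uniformity, this ratio is also bounded below.

*Proof of Theorem 1.1 for $n=4$.* Let $X_j=X(p_j)$, with $p_j$ as in Lemma 3.5. Rescale these manifolds so that $X_j\subset X_{j+1}$ isometrically, and put $M=\bigcup_jX_j$.

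Locally and up to scaling, $M$ is isometric to one of finitely many leaves, to the spacer, or to a member of a uniform family of blocks. Hence
$$\lambda^2\,\mathrm{Rm}\ \text{ takes values in one compact subset of }\mathcal C. \tag{3.2}$$
This gives properties 1 and 2.

Let $\lambda_j$ be the scale of the outermost piece of $X_j$, so that $2\lambda_j\le\lambda_{j+1}\le C\lambda_j$. The spacer attached to $X_j$ has width $c\lambda_j$ and separates $X_j$ from infinity. So $M$ is complete and non-compact.

Fix $o\in X_0$ and let $j\ge2$. A point of $X_j\setminus X_{j-1}$ has scale at most $\lambda_j$, and its distance from $o$ is at least $c\lambda_{j-2}$. Therefore $\lambda\le C(1+d(o,\cdot))$, and (3.2) gives property 3.

Finally, the orbit space of $X_j$ is a disc. Its boundary consists of one arc corresponding to $\partial X_j$ and a string of axes. Adjacent axes meet at the centres of the spherical balls from Lemma 3.1, where their labels form a basis of $\mathbb Z^2$. So $X_j$ is a ball or a linear plumbing of disc bundles over spheres (Orlik and Raymond 1970). It is simply connected, and hence so is $M$. $\square$

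### 3.3 Higher dimensions

To add flat directions with positive Ricci curvature, we need a function that is subharmonic at every scale.

**Lemma 3.6.** *If $D$ is sufficiently large, there is a smooth function $\psi$ on $M$ with*
$$\Delta\psi\ge c\lambda^{-2},\qquad|\nabla\psi|\le C\lambda^{-1},\qquad|\nabla^2\psi|\le C\lambda^{-2},$$
*where $\Delta=\operatorname{tr}\nabla^2$.*

*Proof.* We start on $W$. Take the harmonic function that is $0$ on the incoming boundaries and $1$ on the outgoing boundary. By Hopf's lemma its $t$-derivative is positive on $\partial W$. Add a small positive multiple of the solution of $\Delta\psi_1=1$ with zero boundary values. This gives an invariant, strictly subharmonic function $\psi_0$ with the same boundary values and with $\partial_t\psi_0>0$ on $\partial W$.

On a collar $\Delta t=3F'/F>0$, so increasing affine functions of $t$ are strictly subharmonic. Near each boundary component, take the regularised maximum of $\psi_0$ and such a function whose boundary value is slightly larger. We choose its slope smaller than $\partial_t\psi_0$ at the incoming boundaries and larger at the outgoing one. The result is a strictly subharmonic invariant function $\psi$ on $W$ that is affine and increasing in $t$ near $\partial W$. The same argument, starting from $\psi_1$, gives such a function on each leaf.

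Passing from $g$ to $\tilde g$ changes $\Delta\psi$ by $(\varphi'\log k)\langle\nabla y,\nabla\psi\rangle$. Since $\psi$ is smooth and invariant, $\langle\nabla y,\nabla\psi\rangle=O(y)$, so the change is $O(\zeta)$. We may assume that $\zeta$ in Proposition 2.8 was chosen small enough for $\psi$ to remain strictly subharmonic.

Continue $\psi$ along the necks and bands as an affine function of arclength. The slices have positive mean curvature, so $\Delta\psi>0$ there too. This defines $\psi$ on every piece, up to an additive constant, with the required bounds. On the boundaries of the pieces, the scale-invariant quantity $F\,\partial_t\psi$ lies in an interval $[C^{-1},C]$ that does not depend on $D$.

On a spacer, a function of $t$ satisfies $\Delta\psi=F^{-3}(F^3\psi')'$. The value of $F^3\psi'$ prescribed at the outgoing end is at least $D^2/C^2$ times the value prescribed at the incoming end. For $D>2C$ we can therefore interpolate with $(F^3\psi')'>0$, uniformly in the boundary data. The pieces are arranged in a tree, so the additive constants can be matched. $\square$

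*Proof of Theorem 1.1 for $n\ge5$.* Let $m=n-4$. For small $s>0$ put $\ell=e^{-s\psi}$ and consider $g+\ell^2g_{\mathbb R^m}$ on $M\times\mathbb R^m$. This manifold is simply connected. It is complete, because it is a warped product with complete base and fibre.

Its curvature operator is block diagonal. The blocks are $\mathrm{Rm}_g$ on $\Lambda^2TM$, $-\ell^{-1}\nabla^2\ell\otimes\operatorname{Id}$ on $TM\otimes\mathbb R^m$, and $-\ell^{-2}|\nabla\ell|^2$ on $\Lambda^2\mathbb R^m$. By Lemma 3.6 the last two blocks are $O(s\lambda^{-2})$.

Together with (3.2), this shows for small $s$ that $\operatorname{Scal}$ is comparable to $\lambda^{-2}$. It also shows that $\mathrm{Rm}+\eta\operatorname{Scal}$, the tensor $\frac12\operatorname{Scal}-\operatorname{Ric}$ and the horizontal Ricci curvature are all at least $c\lambda^{-2}$. The mixed Ricci curvature vanishes, and the vertical Ricci curvature is
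$$s\,\Delta\psi-ms^2|\nabla\psi|^2\ge\tfrac12cs\,\lambda^{-2}.$$
Properties 1 and 2 follow. Property 3 holds because the projection to $M$ does not increase distances. $\square$

## 4 Global properties

### 4.1 Topology and volume growth

*Proof of Proposition 1.2.* All gluings in Section 3.2 are equivariant, so $T^2$ acts effectively on $M$ by isometries.

Let $f_j$ be the number of fixed points in $X_j$. The filling of the second child of $p_{j+1}$ contains a fixed point, so $f_{j+1}>f_j$. The manifold $X_j$ is a plumbing on $f_j-1$ spheres, and these are among the spheres of $X_{j+1}$. Hence $H_2(M)$ is free of infinite rank.

The spacer attached to $X_j$ contains a ball of radius $c\lambda_j$. Its volume is $C\lambda_j^4/N_j$, where $N_j$ is the index of $p_j$. By Bishop–Gromov comparison, the asymptotic volume ratio of $M$ is at most $C/N_j$ for every $j$. Since $N_j\to\infty$, it vanishes. $\square$

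### 4.2 Closed manifolds

*Proof of Proposition 1.3.* Take the double of $X_j$. Near the junction the metric is $dt^2+F(-|t|)^2g_{S^3}$, where $F''<0$ and $F'(0)=2\delta<1$. Replace the warping function by the regularised minimum of $F(t)$ and $F(-t)$. By (2.2), the curvature operator is positive in the rounding region. Up to scaling, this region has the same local geometry for every $j$, so (3.2) holds with a compact set independent of $j$. The double is simply connected and has Euler characteristic $2f_j\to\infty$. $\square$

**Remark 4.1.** Ozuch (2026) constructs positive Einstein metrics on closed 4-manifolds of unbounded Euler characteristic. These satisfy property 1, but they cannot satisfy (1.1) with a uniform constant. Indeed, for an Einstein 4-manifold with $\operatorname{Ric}=3g$, condition (1.1) bounds the curvature, Bishop's inequality bounds the volume, and the Gauss–Bonnet formula then bounds the Euler characteristic.

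## Appendix A The smoothing profile

*Proof of Lemma 2.6.* Choose $\mu>0$ with $2\mu(1+\log\Lambda)\le\min(\frac12,\zeta)$. Then choose $0<y_1\le\zeta/2$ with $\mu/(2y_1^2)\ge1/\zeta$. Let $0\le\chi\le1$ be an even cut-off function that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. For $0<y_0\le y_1$ put
$$\varphi(y)=\chi(y/y_1)\,\big(1+y^2/y_0^2\big)^{-\mu}.$$
Let $p=-y\varphi'\log k$. Then $yY'/Y=1-p$, and differentiating gives
$$-y^2\,\frac{Y''}{Y}=yp'+p-p^2.$$

On $(0,y_1]$ we have $p=2\mu s\,\varphi\log k$, where $s=y^2/(y_0^2+y^2)$. Hence
$$0\le p\le2\mu\log\Lambda\le\zeta,\qquad yp'=\big(2(1-s)-2\mu s\big)\,p\ge-2\mu p.$$
It follows that $yp'+p-p^2\ge p/2$, and so
$$-\frac{Y''}{Y}\ge\frac{\mu\,\varphi\log k}{y_0^2+y^2}\ge\frac{\varphi\log k}{\zeta}.$$

On $[y_1,2y_1]$ the function $\varphi$ tends to $0$ in $C^2$ as $y_0\to0$. For small $y_0$, both inequalities of the lemma therefore hold there for all $k\in[1,\Lambda]$. For $y\ge2y_1$ we have $\varphi=0$, and there is nothing to prove. $\square$
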